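\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[A weakly damped Toda chain beyond shocks]{On the continuum limit of a weakly damped Toda chain beyond shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a ring of $N$ particles joined by Toda springs and by linear dashpots of strength $\gamma_N\le1$, on the hyperbolic space-time scale. First we show that the local spectral densities of a modified Lax matrix are approximate entropies, with production bounded uniformly in the damping. Then we prove that if $N\gamma_N\to\infty$, the chain converges strongly, along subsequences, to a weak solution of the $p$-system. This holds for all times and for bounded data of any size, and vacuum is allowed. If also $\gamma_N\to0$, the limit is an entropy solution with bounded velocity and pressure. Finally, we prove that the condition $N\gamma_N\to\infty$ is necessary for every nonconstant datum. In terms of the viscosity $\eps$ and the dispersion $\delta$ of the chain, the threshold is $\delta=o(\eps)$, far beyond the classical range $\delta=O(\eps^2)$.
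\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how much friction is needed for the chain of particles
\begin{equation}\label{chain}
\left\{
\begin{array}{ll}
\ddot y_n=e^{y_{n-1}-y_n}-e^{y_n-y_{n+1}}+\gamma(\dot y_{n+1}-2\dot y_n+\dot y_{n-1}),& n\in\zz,\ s>0,\\[6pt]
y_{n+N}=y_n,
\end{array}
\right.
\end{equation}
to be described, for large $N$ and after shocks have formed, by the $p$-system
\begin{equation}\label{psys}
r_t-p_x=0,\qquad p_t+(e^{-r})_x=0,\qquad x\in\TT=\rr/\zz,\ t>0.
\end{equation}
The dot is the derivative in the microscopic time $s$, and $\gamma=\gamma_N\in[0,1]$. We put
\[
r_n=y_{n+1}-y_n,\qquad p_n=\dot y_n,\qquad a_n=e^{-r_n/2},
\]
so that $a_n^2$ is the pressure. To a sequence $v_n(s)$ we associate the function $v^N(t,x)=v_{\lfloor Nx\rfloor}(Nt)$. The exception is the displacement, for which $y^N(t,x)=N^{-1}y_{\lfloor Nx\rfloor}(Nt)$. We write $U^N=(a^N,p^N)$ and $Q_T=(0,T)\times\TT$. The only assumption on the data is
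\begin{equation}\label{data}
\sup_{N,n}\big(|r_n(0)|+|p_n(0)|\big)<\infty,\qquad (r^N,p^N)(0)\to(r^\ini,p^\ini)\ \text{ in }L^1(\TT),
\end{equation}
with the normalization $y_0(0)=0$. We set $U^\ini=(a^\ini,p^\ini)$, where $a^\ini=e^{-r^\ini/2}$, and $y^\ini(x)=\int_0^xr^\ini$.

The results rest on the following compactness theorem. Weak and entropy solutions are defined in Section \ref{sec:ent}.

\begin{theorem}\label{th:comp}
Assume that $N\gamma_N\to\infty$. Then every subsequence has a further subsequence along which $(y^N,U^N)$ converges in $L^1(Q_T)$, for all $T>0$, to a weak solution $(y,U)$ of \eqref{psys}.
\end{theorem}

This includes the case of a fixed $\gamma>0$. When the damping vanishes, the limit has further properties. We denote by
\[
\EE(U)=\int_\TT\Big(\frac{p^2}2+a^2\Big)dx-\frac12\Big(\int_\TT p\,dx\Big)^2-1
\]
the energy in excess of that of the uniform motion.

\begin{theorem}\label{th:ent}
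Assume that $N\gamma_N\to\infty$ and $\gamma_N\to0$. Then the convergence in Theorem \ref{th:comp} holds in $L^2(Q_T)$, the limit is an entropy solution, and almost everywhere
\begin{equation}\label{region}
\lambda_-:=\operatorname{ess\,inf}(p^\ini-2a^\ini)\le p-2a<p+2a\le\operatorname{ess\,sup}(p^\ini+2a^\ini)=:\lambda_+.
\end{equation}
Moreover,
\begin{equation}\label{relax}
\lim_{t\to\infty}\ \limsup_{N\to\infty}\ \EE(U^N(t))=0.
\end{equation}
\end{theorem}

By \eqref{relax}, the chain loses its excess energy on the microscopic time scale $N$. A harmonic chain with the same dashpots needs a time of order $N^2/\gamma$.

Our main result is that the condition on the damping is exact, whatever the datum.

\begin{theorem}\label{th:sharp}
Assume that $U^\ini$ is not constant. Then $\{U^N\}$ is relatively compact in $L^1(Q_T)$ for every $T>0$ if and only if
\[
N\gamma_N\to\infty .
\]
If $N\gamma_N$ is bounded, there is a $T<\infty$ such that no subsequence converges in measure on $Q_T$.
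\end{theorem}

The question whether a chain of springs reproduces the shocks of gas dynamics goes back to von Neumann; see Lax \cite{La}. Without damping, the continuum equation is valid while its solution is smooth \cite{BLL}, and it can fail at shocks \cite{BJ}. For the Toda chain, the oscillations that replace a shock were analyzed in \cite{VDO,DM}. See also \cite{AN} for a hydrodynamic limit of the undamped chain.

A Taylor expansion turns \eqref{chain} into \eqref{psys} with a viscosity $\eps=\gamma/N$ and a dispersion $\delta$ of order $N^{-2}$. The compensated compactness theory of such limits requires $\delta=O(\eps^2)$, which here means that $\gamma$ stays away from zero. This is so for scalar laws \cite{Sc,KL} and for the Navier--Stokes--Korteweg system \cite{CH,GL}. In \cite{GL} the restriction is even regarded as necessary for strong convergence. The recent works \cite{CEKS,EKK} treat limits near a single shock. On the other hand, Perthame and Ryzhik \cite{PR} showed that the travelling waves of the scalar KdV--Burgers equation converge to entropy shocks as soon as $\delta=o(\eps)$. This raises the problem of the true threshold for general solutions and for systems.

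The condition $N\gamma_N\to\infty$ is precisely $\delta=o(\eps)$, so Theorem \ref{th:sharp} settles this problem for the Toda chain. We know of no published convergence theorem for a system, with general large data, in the range $\eps^2\ll\delta\ll\eps$.

The obstacle in this range is the following. An entropy of \eqref{psys}, evaluated at $(r_n,p_n)$, is produced by the undamped dynamics at a rate that is cubic in the lattice differences. The dissipation only controls $\gamma$ times their squares. We use instead the diagonal entries of $F(L)$, where $L$ is a modification of Flaschka's matrix \cite{Fl}. For the undamped chain these are exactly conserved densities (see, e.g., \cite{Sp}), so only the dashpots produce them. We show that their production is bounded by the dissipation, and that it has a sign in the limit $\gamma\to0$ when $F$ is convex.

As in DiPerna's theory \cite{Di}, we obtain convergence along subsequences, and we do not address uniqueness for \eqref{psys}. The local entropy inequalities are proved only when $\gamma_N\to0$. The proof uses the Lax pair, and other interaction potentials are not covered.

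Section \ref{sec:ent} introduces the notion of solution. In Section \ref{sec:est} we prove the entropy estimates for the chain, and in Section \ref{sec:comp} a compactness criterion. Theorem \ref{th:comp} is proved in Section \ref{sec:conv}, and the first part of Theorem \ref{th:ent} in Section \ref{sec:van}. Section \ref{sec:long} contains the proofs of \eqref{relax} and of Theorem \ref{th:sharp}.

\section{Entropy solutions of the $p$-system}\label{sec:ent}

For a smooth function $F$ and a state $U=(a,p)$, with $a=e^{-r/2}$, we set
\[
\eta_F(U)=\frac1\pi\int_0^\pi F(p+2a\cos\alpha)\,d\alpha,\qquad
q_F(U)=\frac a\pi\int_0^\pi F(p+2a\cos\alpha)\cos\alpha\,d\alpha .
\]
An integration by parts gives $q_F=\frac{2a^2}\pi\int_0^\pi F'(p+2a\cos\alpha)\sin^2\alpha\,d\alpha$. Hence
\begin{equation}\label{qbound}
|q_F|\le\min\big(a\|F\|_\infty,\ a^2\|F'\|_\infty\big).
\end{equation}
It also gives $\partial_pq_F=-\partial_r\eta_F$ and $\partial_rq_F=-a^2\partial_p\eta_F$, so $(\eta_F,q_F)$ is an entropy pair of \eqref{psys}. These pairs are the analogues of the weak entropy pairs of \cite{LPT}. The choice $F(\xi)=\xi$ gives the momentum pair $(p,a^2)$, and $F(\xi)=\xi^2/2$ gives the energy pair $(p^2/2+a^2,pa^2)$.

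Large data may open a vacuum, which in Lagrangian coordinates is a singular part of the strain \cite{Wa}. To record that a vacuum carries no flux, we let the test functions depend on the displacement. For $\varphi\in C_c^\infty([0,\infty)\times\TT\times\rr)$ we define
\begin{align*}
\BB_F(\varphi)={}&\int_0^\infty\!\!\int_\TT\Big[\eta_F(U)(\varphi_t+p\varphi_y)+q_F(U)(\varphi_x+r\varphi_y)\Big]dx\,dt\\
&+\int_\TT\eta_F(U^\ini)\,\varphi(0,x,y^\ini(x))\,dx,
\end{align*}
where the derivatives of $\varphi$ are evaluated at $(t,x,y(t,x))$.

\begin{definition}\label{def}
A pair $(y,U)$, with $U=(a,p)$ and $a=e^{-r/2}$, is a weak solution of \eqref{psys} if the following hold.

C1) For every $T$, $y\in BV(Q_T)\cap L^\infty(Q_T)$ and $a^2r\in L^1(Q_T)$. Moreover $U\in L^\infty(0,\infty;L^2(\TT))$ and $\EE(U(t))\le\EE(U^\ini)$ for a.e. $t$.

C2) $y(t)=y^\ini+\int_0^tp$, and $\partial_xy-r\,dx\,dt$ is a nonnegative singular measure.

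C3) $\BB_F(\varphi)=0$ for $F(\xi)=\xi$ and every $\varphi$.

\noindent It is an entropy solution if, in addition,

C4) $U$ is bounded, and $\BB_F(\varphi)\ge0$ for every smooth convex $F$ and every $\varphi\ge0$.
\end{definition}

Since $y$ is locally bounded, compact support of $\varphi$ in its last variable is immaterial. Test functions independent of $y$ give the momentum equation and the inequalities $\partial_t\eta_F+\partial_xq_F\le0$, including the local energy inequality. Test functions of $t$ and of the position $\ell x+y$, where $\ell$ is the spacing of the chain at rest, give their Eulerian forms.

\section{Spectral entropy estimates}\label{sec:est}

We take $N\ge3$. Sequences are $N$-periodic, sums run over one period, and $\|v\|^2=\sum|v_n|^2$. We write $\nabla v_n=v_{n+1}-v_n$ and $\Delta v_n=\nabla v_n-\nabla v_{n-1}$. Constants $C$ depend only on the bound in \eqref{data} and on the quantities shown as subscripts.

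\subsection{Inequalities for functions of a matrix}
Our matrices are indexed by two periods, that is, by $\zz/2N\zz$. We use the scalar product $\lb X,Y\rb=\frac12\operatorname{tr}X^*Y$ and its norm $\|X\|$. The next lemma is classical; see \cite{Bh} for the formula for the derivative $DF(A)$ of $A\mapsto F(A)$.

\begin{lemma}\label{lem:mat}
Let $A,A',E,X$ be real symmetric matrices, $F$ a smooth function with $F''$ bounded, and $f=F'$. Then
\begin{gather}
\|f(A')X-Xf(A)\|\le\|f'\|_\infty\|A'X-XA\|,\label{lip}\\
\big|\lb X,DF(A)E\rb-\lb E,Xf(A)\rb\big|\le\|f'\|_\infty\|E\|\,\|[A,X]\|.\label{chainrule}
\end{gather}
In \eqref{lip}, $f$ may be complex valued. If $f'\ge-\kappa$, then
\begin{equation}\label{mono}
\lb A'X-XA,\ f(A')X-Xf(A)\rb\ge-\kappa\|A'X-XA\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Use an eigenbasis of $A'$ for the rows and one of $A$ for the columns. The matrices in \eqref{lip} and \eqref{mono} then have entries $(\lambda_i'-\lambda_j)X_{ij}$ and $(f(\lambda_i')-f(\lambda_j))X_{ij}$, and both inequalities hold term by term.

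In an eigenbasis of $A$, the map $DF(A)$ multiplies $E_{ij}$ by the mean of $f$ between $\lambda_i$ and $\lambda_j$. This mean differs from $\frac12(f(\lambda_i)+f(\lambda_j))$ by at most $\|f'\|_\infty|\lambda_i-\lambda_j|$. The Cauchy--Schwarz inequality gives \eqref{chainrule}.
\end{proof}

Given sequences $a_n>0$ and $b_n$, let $L=L(a,b)$ be the symmetric matrix with $L_{nn}=b_n$, $L_{n,n+1}=a_n$, and zero entries between non-neighbouring sites. Let $L'$ be its shift, $L'_{jk}=L_{j+1,k+1}$. We write
\[
m_n=f(L)_{nn},\qquad u_n=f(L)_{n,n+1}.
\]

\begin{lemma}\label{lem:jac}
For real or complex $f$ with bounded derivative,
\begin{equation}\label{jac}
\|\nabla m\|^2+2\|\nabla u\|^2\le\|f'\|_\infty^2\big(\|\nabla b\|^2+2\|\nabla a\|^2\big),\qquad |u_n|\le\|f'\|_\infty a_n .
\end{equation}
If $f'\ge-\kappa$, then $u_n\ge-\kappa a_n$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{lip} with $A=L$, $A'=L'$ and $X=I$. Next let $X$ be the projection on the sites $n+1,\dots,n+N$. Then $[L,X]$ has four nonzero entries, equal to $\pm a_n$. By periodicity, the corresponding entries of $[f(L),X]$ are $\pm u_n$, with the same signs. Now apply \eqref{lip} and \eqref{mono} with $A=A'=L$.
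\end{proof}

\subsection{Energy estimates}
Let $h_n=|\nabla r_n|$, and let $\overline a_n$ and $\underline a_n$ be the larger and the smaller of $a_n,a_{n+1}$. The dissipation is measured by
\[
d_n^2=h_n|\nabla(a^2)_n|=\overline a_n^{\,2}h_n(1-e^{-h_n}),\qquad D^2=\|\nabla p\|^2+\|d\|^2 .
\]
We shall use the elementary inequalities
\begin{equation}\label{elem}
2|\nabla a_n|\le d_n,\qquad \overline a_nh_n|\nabla a_n|\le d_n^2,\qquad \overline a_n\min(h_n,K)\le\sqrt{2K}\,d_n\quad(K\ge1).
\end{equation}
The first follows from $|\nabla a_n|=(a_n+a_{n+1})\tanh(h_n/4)$, and the second is immediate. The third follows from $\min(h,K)^2\le Kh\min(h,1)\le2Kh(1-e^{-h})$.

\begin{lemma}\label{lem:energy}
The solution of \eqref{chain} is global. With $\bar p_N=N^{-1}\sum p_n$, which is conserved, we have for all $s\ge0$
\begin{gather}
\sum\big(p_n^2+a_n^2+|r_n|\big)\le CN,\qquad\gamma\int_0^\infty D^2\,ds\le CN,\label{energy}\\
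\gamma\|r\|^2\le CN^{5/3},\label{rtwo}\\
\int_0^s\sum\big[(p_n-\bar p_N)^2+r_na_n^2\big]\,ds'\ge-CN^2 .\label{virial}
\end{gather}
Moreover $|y^N(t,x)|\le C(1+t)$.
\end{lemma}

\begin{proof}
Let $v_n=p_n-\gamma\nabla r_{n-1}$. This is a discrete form of the effective velocity of Kanel' and of Bresch--Desjardins, used for the inviscid limit in \cite{CP,GL}. It satisfies $\dot v_n=a_{n-1}^2-a_n^2$ and $\dot r_n=\nabla v_n+\gamma\Delta r_n$. Summation by parts gives
\[
\frac d{ds}\sum\Big(\frac{p_n^2}2+a_n^2\Big)=-\gamma\|\nabla p\|^2,\qquad
\frac d{ds}\sum\Big(\frac{v_n^2}2+a_n^2\Big)=-\gamma\|d\|^2 .
\]
Both sums are initially at most $CN$. Since $\sum r_n=0$ and $r_n^-\le a_n^2$, we get \eqref{energy} and global existence.

We also get $\gamma\|\nabla r\|=\|p-v\|\le C\sqrt N$. Comparing $r_n$ with its mean over $k\le N$ consecutive sites gives $\max|r_n|\le CN/k+\sqrt k\,\|\nabla r\|$. With $k=\lfloor N^{1/3}\rfloor$ we find $\gamma\max|r_n|\le CN^{2/3}$, and \eqref{rtwo} follows.

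Finally, $\tilde y_n=y_n-N^{-1}\sum_jy_j$ satisfies $|\tilde y_n|\le\sum|r_j|\le CN$, which gives the bound on $y^N$. We have
\[
\frac d{ds}\Big(\sum\tilde y_np_n+\frac\gamma2\|r\|^2\Big)=\sum\big[(p_n-\bar p_N)^2+r_na_n^2\big].
\]
Since $|\sum\tilde y_np_n|\le CN^2$ and $\|r(0)\|^2\le CN$, this proves \eqref{virial}.
\end{proof}

\subsection{The modified Lax matrix}\label{sub:lax}
In this subsection $N\gamma\ge1$. If the damping added a multiple of the second difference of $L$ to the Lax equation, then \eqref{mono} would make $\operatorname{tr}F(L)$ nonincreasing for every convex $F$. The dashpots act on the velocities only. We therefore change the velocity so as to transfer half of the viscosity to the strain; changes of this kind are familiar for the Korteweg system \cite{CH}. Here the change has to be switched off slowly near the vacuum.

We set
\[
R=1+\tfrac12\log(1/\gamma),\qquad\vartheta(r)=\min\big(1,(2-r/R)^+\big),\qquad g(r)=\int_0^r\vartheta^2,
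\]
and we define $\theta_n=\vartheta(r_n)^2$, $g_n=g(r_n)$ and
\[
b_n=p_n-\frac\gamma2\nabla g_{n-1},\qquad L=L(a,b).
\]
As a function of $a=e^{-r/2}$, $g$ is Lipschitz with constant $2e^R=2e/\sqrt\gamma$. Hence
\begin{equation}\label{bp}
|b_n-p_n|\le e\sqrt\gamma\,|\nabla a_{n-1}|,\qquad\|L'-L\|\le CD .
\end{equation}
Also $R\le C\log N$, and $r_n\ge-C\log N$ by \eqref{energy}. Thus $|\nabla g_n|\le\min(h_n,C\log N)$, and \eqref{elem} gives
\begin{equation}\label{slow}
\overline a_n|\nabla g_n|\le C\sqrt{\log N}\,d_n,\qquad\overline a_n|\vartheta(r_{n+1})-\vartheta(r_n)|\le CR^{-1/2}d_n .
\end{equation}

Let $B$ be the antisymmetric matrix with $B_{n,n+1}=-a_n/2$ and zero entries between non-neighbouring sites. Then $[B,L]$ has diagonal entries $a_{n-1}^2-a_n^2$, entries $-\frac12a_n\nabla b_n$ between $n$ and $n+1$, and no others. So \eqref{chain} becomes $\dot L=[B,L]+E$, where the symmetric matrix $E$ is given by
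\[
E_{nn}=\frac\gamma2(c_n-c_{n-1}),\qquad c_n=(2-\theta_n)\nabla p_n,\qquad E_{n,n+1}=-\frac\gamma4a_n\Delta g_n .
\]
By \eqref{slow}, $\|E\|\le C\gamma\sqrt{\log N}\,D$. We define the discrete entropy and its flux by
\[
\eta_n=F(L)_{nn},\qquad q_n=a_nF(L)_{n,n+1}.
\]
Since $DF(L)[B,L]=[B,F(L)]$, they satisfy
\begin{equation}\label{local}
\dot\eta_n+q_n-q_{n-1}=(DF(L)E)_{nn}.
\end{equation}

Let $\FF$ be the set of sums of a multiple of $\xi^2$ and a function in $C_c^\infty(\rr)$. For $F\in\FF$, with $f=F'$ and $w_n=a_nu_n$, the entropy production is
\[
\sigma_n=c_n\nabla m_n-\nabla g_n\nabla w_n .
\]
We call a sequence $\varphi_n$ \emph{$K$-regular} if $|\nabla\varphi_n|\le K(1+|r_n|)/N$ for all $n$. By \eqref{rtwo} and the bound $a_n(1+|r_n|)\le C(1+a_n\log N)$, such a sequence satisfies
\begin{equation}\label{reg}
\sqrt\gamma\,\|\nabla\varphi\|\le CKN^{-1/6},\qquad\|a\nabla\varphi\|\le CKN^{-1/2}\log N .
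\end{equation}

We now split the right-hand side of \eqref{local} into a bounded measure and a term that vanishes in a negative norm. This is Tartar's splitting \cite{Ta}. For scalar laws with a nonlocal dissipation it is carried out in \cite[Section 6]{CIP}.

\begin{proposition}[Entropy balance]\label{prop:bal}
Let $F\in C_c^\infty(\rr)$, and let $\varphi_n(s)$ be locally Lipschitz in $s$ and $K$-regular. Then
\begin{equation}\label{bal}
\frac d{ds}\sum\varphi_n\eta_n=\sum\big(\eta_n\dot\varphi_n+q_n\nabla\varphi_n\big)-\frac\gamma2\sum\varphi_{n+1}\sigma_n+\mathcal R,
\end{equation}
where
\begin{equation}\label{bal2}
\frac1N\int_0^{NT}|\mathcal R|\,ds\le C_FK\sqrt T\,N^{-1/6},\qquad
\frac\gamma N\int_0^\infty\sum|\sigma_n|\,ds\le C\|F''\|_\infty .
\end{equation}
If $\varphi_n\equiv1$, then \eqref{bal} holds with $\mathcal R=0$ for all $F\in\FF$.
\end{proposition}

\begin{proof}
Multiply \eqref{local} by $\varphi_n$ and sum. With $\Phi=\diag(\varphi_n)$, the right-hand side gives $\lb\Phi,DF(L)E\rb$. By \eqref{chainrule} we may replace this by $\lb E,\Phi f(L)\rb$, with an error at most $C_F\|E\|\,\|a\nabla\varphi\|$. Summing by parts,
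\begin{align*}
\lb E,\Phi f(L)\rb&=\sum\varphi_nm_nE_{nn}+\sum(\varphi_n+\varphi_{n+1})u_nE_{n,n+1}\\
&=-\frac\gamma2\sum\varphi_{n+1}\sigma_n-\frac\gamma2\sum c_nm_n\nabla\varphi_n
+\frac\gamma4\sum\nabla g_n\big(w_n\nabla\varphi_n+w_{n+1}\nabla\varphi_{n+1}\big).
\end{align*}
All the error terms vanish if $\varphi_n\equiv1$. For $F\in C_c^\infty(\rr)$ we have $|m_n|\le C_F$ and $|w_n|\le C_Fa_n^2$. Therefore \eqref{slow} and \eqref{reg} give
\[
|\mathcal R|\le C_F\gamma D\big(\|\nabla\varphi\|+\sqrt{\log N}\,\|a\nabla\varphi\|\big)\le C_FKN^{-1/6}\sqrt\gamma\,D .
\]
The first bound in \eqref{bal2} follows from \eqref{energy} and the Cauchy--Schwarz inequality.

By the mean value theorem, $\nabla g_n=\tilde\theta_n\nabla r_n$ with $\tilde\theta_n$ between $\theta_n$ and $\theta_{n+1}$. Likewise $\nabla r_n=-2\nabla a_n/\Lambda_n$ with $\Lambda_n$ between $a_n$ and $a_{n+1}$. Since
\[
\nabla w_n=\Lambda_n\nabla u_n+(a_{n+1}-\Lambda_n)u_{n+1}+(\Lambda_n-a_n)u_n,
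\]
we obtain
\begin{equation}\label{sigma}
\sigma_n=(2-\theta_n)\nabla p_n\nabla m_n+2\tilde\theta_n\nabla a_n\nabla u_n+\tilde\theta_n\rho_n,
\end{equation}
where $\rho_n=h_n\big(|a_{n+1}-\Lambda_n|u_{n+1}+|\Lambda_n-a_n|u_n\big)$. By \eqref{jac} and \eqref{elem}, $|\rho_n|\le\|F''\|_\infty d_n^2$. Using \eqref{jac} and \eqref{bp} for the other terms, we find $\sum|\sigma_n|\le C\|F''\|_\infty D^2$. Together with \eqref{energy}, this gives the second bound.
\end{proof}

\begin{proposition}[Sign of the production]\label{prop:sign}
Let $F\in\FF$ satisfy $F''\ge-\kappa$, with $0\le\kappa\le1$. Let $\varphi_n=\psi_n^2$, where $|\psi_n|\le1$ and $\psi_n$ is $K$-regular. Then
\[
\sum\varphi_{n+1}\sigma_n\ge-C\kappa D^2-C_{F,K}R^{-1/2}(1+D^2),
\]
where $C$ does not depend on $F$ or $K$.
\end{proposition}

\begin{proof}
Call a quantity \emph{small} if its modulus is at most $C_{F,K}R^{-1/2}(1+D^2)$. Note that $\sqrt\gamma$ and $N^{-1/2}\log N$ are both at most $CR^{-1/2}$.

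Lemma \ref{lem:jac} and \eqref{elem} give $\rho_n\ge-\kappa d_n^2$. By \eqref{bp}, replacing $\nabla p_n$ by $\nabla b_n$ in \eqref{sigma} changes the sum by a small quantity. It is therefore enough to prove the stated lower bound for each of
\begin{align*}
S_1&=\sum\varphi_{n+1}\big(\theta_n\nabla b_n\nabla m_n+2\tilde\theta_n\nabla a_n\nabla u_n\big),\\
S_2&=\sum\varphi_{n+1}(1-\theta_n)\nabla b_n\nabla m_n .
\end{align*}

\emph{The sum $S_1$.} Let $X=\diag(X_n)$ with $X_n=\psi_{n+1}\vartheta(r_n)$. By \eqref{slow} and \eqref{reg},
\[
\|[L',X]\|=\Big(2\sum a_{n+1}^2|\nabla X_n|^2\Big)^{1/2}\le C_KR^{-1/2}(1+D).
\]
By \eqref{lip}, $[f(L'),X]$ obeys the same bound up to a factor $C_F$. We insert
\[
L'X-XL=X(L'-L)+[L',X]
\]
and the same identity for $f(L)$ into \eqref{mono}. It follows that
\[
\lb X(L'-L),X(f(L')-f(L))\rb=\sum X_n^2\nabla b_n\nabla m_n+\sum(X_n^2+X_{n+1}^2)\nabla a_n\nabla u_n
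\]
is at least $-C\kappa D^2$, up to a small quantity. This expression differs from $S_1$ by
\[
\sum\big[\varphi_{n+1}(\theta_n+\theta_{n+1}-2\tilde\theta_n)+\theta_{n+1}\nabla\varphi_{n+1}\big]\nabla a_n\nabla u_n .
\]
Since $|r_{n+1}|\le C\log N$ when $\theta_{n+1}\ne0$, the modulus of the bracket is at most
\[
2|\vartheta(r_{n+1})-\vartheta(r_n)|+C_KN^{-1}\log N.
\]
As $|\nabla a_n|\le\min(\overline a_n,d_n)$, the difference is small by \eqref{slow}.

\emph{The sum $S_2$.} Only sites with $r_n>R$ contribute. Put $z_n=m_n-f(b_n)$. Since $\nabla b_n\,(f(b_{n+1})-f(b_n))\ge-\kappa|\nabla b_n|^2$, it suffices to show that
\begin{equation}\label{vac}
\Big(\sum_{r_n>R}|\nabla z_n|^2\Big)^{1/2}\le C_FR^{-1/2}D .
\end{equation}
The sequence $z$ depends linearly on $f$ and vanishes for $f(\xi)=\xi$. By Fourier inversion, it is enough to prove \eqref{vac} for $f(\xi)=e^{ik\xi}$ with the constant $C(1+k^2)$.

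Let $W_n=(e^{ilL})_{n,n+1}$, $j_n=a_nW_n$ and $\tau_n=e^{i(k-l)b_n}$. We have
\[
\partial_l(e^{ilL})_{nn}=ib_n(e^{ilL})_{nn}+i(j_n+j_{n-1}),
\]
so $z_n=i\int_0^k\tau_n(j_n+j_{n-1})\,dl$. Hence
\begin{equation}\label{duh}
\nabla z_n=i\int_0^k\big(2j_n\nabla\tau_n+\tau_{n+1}\nabla j_n+\tau_n\nabla j_{n-1}\big)dl .
\end{equation}
Lemma \ref{lem:jac} gives $|W_n|\le\min(1,|l|a_n)$ and $\|\nabla W\|\le C|l|D$.

Suppose that $r_n>R$. Then $|j_n\nabla\tau_n|\le e^{-R/2}|k||\nabla b_n|$. For $n'\in\{n-1,n\}$ we have $\underline a_{n'}\le e^{-R/2}$, and so
\[
|\nabla j_{n'}|\le e^{-R/2}|\nabla W_{n'}|+(1+|k|)\min(1,\overline a_{n'})|\nabla a_{n'}| .
\]
If $h_{n'}\le R/2$, then $\overline a_{n'}\le e^{-R/4}$. If $h_{n'}>R/2$, then $|\nabla a_{n'}|^2\le|\nabla(a^2)_{n'}|\le2d_{n'}^2/R$. In both cases
\[
\min(1,\overline a_{n'})|\nabla a_{n'}|\le CR^{-1/2}d_{n'}.
\]
Minkowski's inequality in \eqref{duh} now yields \eqref{vac}.
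\end{proof}

\section{Compactness tools}\label{sec:comp}

We first compare the discrete entropies with those of the $p$-system.

\begin{lemma}\label{lem:loc}
Let $F\in C_c^\infty(\rr)$ and $L=L(a,b)$. Suppose that $(\nabla a)^N$, $(\nabla p)^N$ and $(b-p)^N$ tend to zero in measure on $Q_T$. Then
\[
\eta^N-\eta_F(U^N)\to0,\qquad q^N-q_F(U^N)\to0\qquad\text{in }L^1(Q_T).
\]
The same statement holds on $\TT$ at $t=0$.
\end{lemma}

\begin{proof}
Consider any sequence of such matrices, with $N\to\infty$, for which $a_j\to a_*\ge0$ and $b_j\to p_*$ for each fixed $j$. Near the site $0$, the entries of each power of $L$ converge to those of the same power of the operator on $\ell^2(\zz)$ with symbol $p_*+2a_*\cos\alpha$. This operator is bounded. By the method of moments, the spectral measures of the vectors $e_0$ and $e_0\pm e_1$ converge weakly. Hence $\eta_0\to\eta_F(a_*,p_*)$ and $q_0\to q_F(a_*,p_*)$.

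Arguing by contradiction, we obtain a uniform version. For $M,\eps>0$ there is a $k$ such that $|\eta_n-\eta_F(a_n,p_n)|+|q_n-q_F(a_n,p_n)|\le\eps$ whenever $N\ge k$, $a_n+|p_n|\le M$, and
\[
|a_j-a_n|+|b_j-p_n|\le1/k\qquad\text{for }|j-n|\le k .
\]
With \eqref{energy} and the hypothesis, this gives convergence in measure. All the functions involved are bounded in $L^2$, since $|\eta_n|\le C_F$ and $|q_n|\le C_Fa_n$. So the convergence holds in $L^1$.
\end{proof}

The next lemma reduces the Young measure. Its proof adapts the argument of Lions, Perthame and Tadmor \cite{LPT} for gases with adiabatic exponent larger than $3$.

\begin{lemma}\label{lem:rig}
Let $\nu$ be a probability measure on $\{(a,p):a>0\}$ with finite second moments, and let $\lb\cdot\rb$ denote integration against $\nu$. If
\begin{equation}\label{tartar}
\lb\eta_Fq_G-\eta_Gq_F\rb=\lb\eta_F\rb\lb q_G\rb-\lb\eta_G\rb\lb q_F\rb\qquad\text{for all }F,G\in C_c^\infty(\rr),
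\end{equation}
then $\nu$ is a Dirac mass.
\end{lemma}

\begin{proof}
To a state $(a,p)$ we associate the interval $I=(p-2a,p+2a)$ and the probability density $\chi(\xi)=\pi^{-1}(4a^2-(\xi-p)^2)^{-1/2}\mathbf 1_I(\xi)$. Then $\eta_F=\int F\chi$ and $q_F=\frac12\int(\xi-p)F\chi$.

By Fatou's lemma, the integrable function $\bar\chi=\lb\chi\rb$ is lower semicontinuous. So $S=\{\bar\chi>0\}$ is open, and $1/\bar\chi$ is locally bounded on $S$. For $(a,p)$ in the support of $\nu$, the interval $I$ lies in $S$, hence in one of its components. Fix a component $J$, and put $P=\lb p\chi\rb/\bar\chi\in L^1_{loc}(J)$. Relation \eqref{tartar} implies that
\begin{equation}\label{kernel}
\frac{\lb\chi(\xi)\chi(\zeta)\rb}{\bar\chi(\xi)\bar\chi(\zeta)}=1-\frac{P(\zeta)-P(\xi)}{\zeta-\xi}\qquad\text{for a.e. }(\xi,\zeta)\in J^2 .
\end{equation}

The mean of the left-hand side over $[x,x+h]^2\subset J^2$ is $\lb Z^2\rb$, where $Z=h^{-1}\int_x^{x+h}\chi/\bar\chi$. Since $\lb Z\rb=1$, this mean is at least $1$. We multiply by a nonnegative $\phi\in C_c^\infty(J)$ and integrate in $x$. The left-hand side of \eqref{kernel} is nonnegative, so Tonelli's theorem applies. For small $h$ we obtain
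\[
\frac1{h^2}\int_0^h\!\!\int_0^h\!\!\int P(x)\frac{\phi(x-\zeta)-\phi(x-\xi)}{\zeta-\xi}\,dx\,d\xi\,d\zeta\le0 .
\]
Letting $h\to0$ gives $-\int P\phi'\le0$. Thus $P$ is nonincreasing on $J$.

Now draw $(a,p)$ from $\nu$ conditioned on $\{I\subset J\}$, and then draw $\xi$ with density $\chi$. The conditional mean of $\xi$ given $(a,p)$ is $p$, and that of $p$ given $\xi$ is $P(\xi)$. Therefore
\[
\operatorname{Var}(p)=\operatorname{Cov}(\xi,p)=\operatorname{Cov}(\xi,P(\xi))\le0 .
\]
So $p$ is almost surely constant on $\{I\subset J\}$, and $P$ is constant on $J$. By \eqref{kernel}, $\int_A\chi$ has zero variance under $\nu$ for every interval $A\subset J$. The choice $A=J$ shows that $I\subset J$ almost surely. Intervals with rational endpoints then show that $\chi$, and with it $(a,p)$, is almost surely constant.
\end{proof}

We use the div--curl lemma of Conti, Dolzmann and M\"uller \cite{CDM}. Let $\Omega$ be a bounded Lipschitz domain, and let $W^{-1,1}$ be the dual of $W_0^{1,\infty}(\Omega)$. Suppose that the vector fields $Y_k$ and $Z_k$ converge weakly in $L^2$ to $Y$ and $Z$. Suppose also that $\operatorname{div}Y_k$ and $\operatorname{curl}Z_k$ are relatively compact in $W^{-1,1}$, and that $Y_k\cdot Z_k$ is equi-integrable. Then $Y_k\cdot Z_k\rightharpoonup Y\cdot Z$ in $L^1$.

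\begin{proposition}\label{prop:comp}
Let $V_k=(a_k,p_k)$ be functions on $Q_T$ with $a_k^2+p_k^2+|\log a_k|$ bounded in $L^1$. Suppose that, for every $F\in C_c^\infty(\rr)$, the sequence $\partial_t\eta_F(V_k)+\partial_xq_F(V_k)$ is locally the sum of a bounded sequence of measures and a sequence tending to zero in $W^{-1,1}$. Then a subsequence of $(\log a_k,p_k)$ converges a.e. to a finite limit.
\end{proposition}

\begin{proof}
A subsequence of $(\log a_k,p_k)$ generates a Young measure. We regard it as a family of probability measures $\nu_{t,x}$ on $\{a>0\}$, with finite second moments for a.e. $(t,x)$.

On a rectangle, bounded sets of measures are relatively compact in $W^{-1,1}$, because $W_0^{1,\infty}$ embeds compactly in the continuous functions. By \eqref{qbound}, the fields $(\eta_F,q_F)(V_k)$ and $(q_G,-\eta_G)(V_k)$ and their scalar product are bounded in $L^2$. So the div--curl lemma gives \eqref{tartar} at a.e. point. This holds first for a countable dense family of pairs $F,G$, and then for all pairs by continuity. By Lemma \ref{lem:rig}, a.e. $\nu_{t,x}$ is a Dirac mass. Hence the subsequence converges in measure, and a further subsequence converges a.e.
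\end{proof}

\section{Convergence to the $p$-system}\label{sec:conv}

Here we prove Theorem \ref{th:comp}. We assume $N\gamma_N\to\infty$ and use the matrix $L$ of Section \ref{sub:lax}.

\medskip
\noindent{\bf Step I. Compactness.}
By \eqref{energy} and \eqref{bp}, the squared $L^2(Q_T)$ norms of $(\nabla a)^N$, $(\nabla p)^N$ and $(b-p)^N$ are at most
\begin{equation}\label{grad}
\frac C{N^2}\int_0^\infty D^2\,ds\le\frac C{N\gamma}\longrightarrow0 .
\end{equation}
At $t=0$ these functions tend to zero in $L^1(\TT)$, by \eqref{data} and \eqref{bp}. So Lemma \ref{lem:loc} applies.

Let $F\in C_c^\infty(\rr)$, and let $\varphi\in W_0^{1,\infty}(Q_T)$ have Lipschitz constant $K$. The cell averages $\varphi_n(s)=N\int_{n/N}^{(n+1)/N}\varphi(s/N,x)\,dx$ are $K$-regular. Integrating \eqref{bal} gives
\[
\Big|\iint_{Q_T}\big(\eta^N\varphi_t+\tilde q^N\varphi_x-\mu^N\varphi\big)\Big|\le C_{F,T}KN^{-1/6},
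\]
where $\tilde q^N(t,x)=\int_0^1q^N(t,x-\lambda/N)\,d\lambda$ and $\mu_n=\frac12N\gamma\sigma_{n-1}$. By \eqref{bal2}, $\|\mu^N\|_{L^1}\le C\|F''\|_\infty$.

Lemma \ref{lem:jac}, applied to $F$ in place of $f$, gives $\sum|\nabla q_n|\le C_F\sqrt N\,D$. So $\tilde q^N-q^N\to0$ in $L^1(Q_T)$, by \eqref{grad}. With Lemma \ref{lem:loc} we conclude that
\[
\partial_t\eta_F(U^N)+\partial_xq_F(U^N)+\mu^N\to0\qquad\text{in }W^{-1,1}.
\]

By Proposition \ref{prop:comp} and a diagonal argument, $(r^N,p^N)\to(r,p)$ a.e. along a subsequence. By \eqref{energy}, $U^N\to U$ in $L^1(Q_T)$ for all $T$. Hence $y^N\to y=y^\ini+\int_0^tp$ in $L^1(Q_T)$, and we may assume that this convergence also holds a.e.

The function $y$ is bounded on $Q_T$. The measure $\partial_xy$ is the weak limit of $r^N$, so $y\in BV(Q_T)$. The negative parts of $r^N$ are bounded in $L^2(Q_T)$, and Fatou's lemma gives
\begin{equation}\label{strain}
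\partial_xy\ge r\,dx\,dt .
\end{equation}
Since $re^{-r}\le1$, estimates \eqref{energy} and \eqref{virial} bound $(a^N)^2r^N$ in $L^1(Q_T)$. Condition C1) now follows from Fatou's lemma, the conservation of momentum and the decrease of the energy.

\medskip
\noindent{\bf Step II. The entropy balance in the limit.}
Let $F\in C_c^\infty(\rr)$, and let $\varphi(t,x,y)$ be a test function. The sequence $\varphi_n(s)=\varphi(s/N,n/N,y_n(s)/N)$ is $K$-regular, with $K$ depending only on $\varphi$. Almost everywhere,
\[
(N\dot\varphi)^N\to\varphi_t+p\varphi_y,\qquad(N\nabla\varphi)^N\to\varphi_x+r\varphi_y .
\]
The products of these functions with $\eta^N$ and $q^N$ are dominated by constant multiples of $1+|p^N|$ and $a^N(1+|r^N|)$, respectively. Both are bounded in $L^{3/2}(Q_T)$. By Lemma \ref{lem:loc} and Vitali's theorem, we may pass to the limit in the time integral of \eqref{bal}:
\begin{equation}\label{limit}
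\BB_F(\varphi)=\lim_{N\to\infty}\frac\gamma{2N}\int_0^\infty\sum\varphi_{n+1}\sigma_n\,ds .
\end{equation}
In particular, if $\mu_F$ is a weak-$*$ cluster point of $|\mu^N|$ on $[0,\infty)\times\TT$, then
\begin{equation}\label{limit2}
|\BB_F(\varphi)|\le\int\sup_y|\varphi(t,x,y)|\,d\mu_F(t,x)\le C\|F''\|_\infty\|\varphi\|_\infty .
\end{equation}

\medskip
\noindent{\bf Step III. The momentum equation.}
Choose $F_1\in C_c^\infty(\rr)$ with $F_1(\xi)=\xi$ on $[-1,1]$, and put $F_k(\xi)=kF_1(\xi/k)$. Then $\|F_k''\|_\infty\le C/k$, so $\BB_{F_k}(\varphi)\to0$ by \eqref{limit2}. Moreover $|\eta_{F_k}|\le C(a+|p|)$ and $|q_{F_k}|\le Ca^2$, and $(\eta_{F_k},q_{F_k})=(p,a^2)$ once $k\ge|p|+2a$. By C1) and dominated convergence we obtain C3).

\medskip
\noindent{\bf Step IV. Identification of the strain.}
Let $\tilde r$ be the density of the absolutely continuous part of $\partial_xy$. In view of \eqref{strain}, condition C2) follows once we show that $\tilde r=r$ a.e.

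Almost every point $(t_*,x_*)$ has the following properties, where a star denotes the value at that point and $k$ is any positive integer.
\begin{itemize}
\item It is a Lebesgue point of $p$, $q_{F_k}(U)$ and $rq_{F_k}(U)$.
\item The balls $B_\eps$ centred there satisfy $\mu_{F_k}(B_\eps)=O(\eps^2)$.
\item With $\ell(t,x)=y_*+p_*(t-t_*)+\tilde r_*(x-x_*)$, we have $\int_{B_\eps}|y-\ell|=o(\eps^3)$.
\end{itemize}
The last property is the Calder\'on--Zygmund differentiability of $BV$ functions \cite[Theorem 3.83]{AFP}.

Take $\phi$ smooth and supported in the unit ball, with $\int\phi=1$. Take $\zeta\in C_c^\infty(\rr)$ with $\zeta(0)=0$ and $\zeta'(0)=1$. Set
\[
\varphi^\eps(t,x,y)=\frac1\eps\,\phi\Big(\frac{t-t_*}\eps,\frac{x-x_*}\eps\Big)\,\zeta\Big(\frac{y-\ell(t,x)}\eps\Big).
\]
By \eqref{limit2}, $\BB_{F_k}(\varphi^\eps)=O(\eps)$. On the other hand,
\[
\BB_{F_k}(\varphi^\eps)=\frac1{\eps^2}\iint_{B_\eps}\Big[\zeta\,\big(\eta_{F_k}\partial_1\phi+q_{F_k}\partial_2\phi\big)+\phi\,\zeta'\,\big(\eta_{F_k}(p-p_*)+q_{F_k}(r-\tilde r_*)\big)\Big].
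\]
After rescaling to the unit ball, the argument of $\zeta$ tends to zero in measure. So the right-hand side tends to $q_{F_k}(U_*)(r_*-\tilde r_*)$. For large $k$ we have $q_{F_k}(U_*)=a_*^2>0$, and hence $r_*=\tilde r_*$. This proves Theorem \ref{th:comp}. \qed

\section{Vanishing damping}\label{sec:van}

We now assume also that $\gamma_N\to0$, so that $R\to\infty$. We prove all the assertions of Theorem \ref{th:ent} except \eqref{relax}.

\medskip
\noindent{\bf Step I. Entropy inequalities.}
Let $F\in C_c^\infty(\rr)$ satisfy $F''\ge-\kappa$, with $0\le\kappa\le1$, and let $\psi$ be a test function with $|\psi|\le1$. By \eqref{limit}, Proposition \ref{prop:sign} and \eqref{energy},
\[
\BB_F(\psi^2)\ge-C\kappa .
\]
Given a test function $0\le\varphi\le1/2$, take $\psi=\beta\sqrt{\varphi+\eps}$, where the cutoff $\beta$ has values in $[0,1]$ and equals $1$ on the support of $\varphi$. Then $\psi^2=\varphi+\eps\beta^2$. Letting $\eps\to0$, we get $\BB_F(\varphi)\ge-C\kappa$.

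Next let $F$ be convex with $F''\in C_c^\infty(\rr)$. Let $\beta\in C_c^\infty(\rr)$ be nonnegative and equal to $1$ near $0$. The functions $F(\xi)\beta(\xi/k)$ have uniformly bounded first derivatives, and their second derivatives are at least $-C_F/k$. We let $k\to\infty$, using dominated convergence as in Step III of Section \ref{sec:conv}. This gives $\BB_F(\varphi)\ge0$ for all $\varphi\ge0$.

\medskip
\noindent{\bf Step II. The invariant region.}
Choose such an $F$ which is nonnegative and vanishes exactly on $[\lambda_-,\lambda_+]$. Test functions depending only on $t$ give
\[
\int_\TT\eta_F(U(t))\,dx\le\int_\TT\eta_F(U^\ini)\,dx=0\qquad\text{for a.e. }t,
\]
which is \eqref{region}. Hence $U$ is bounded. Any smooth convex function agrees on $[\lambda_-,\lambda_+]$ with one whose second derivative has compact support. So C4) holds.

\medskip
\noindent{\bf Step III. Convergence of the energy.}
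Fix $M$ such that $[-M,M]$ contains $[\lambda_-,\lambda_+]$ and the spectrum of $L(0)$ for every $N$. Choose $G\in C_c^\infty(\rr)$ with $G=\xi^2/2$ on $[-M,M]$ and $G''\le1$. For example, take $G=\frac12\xi^2\beta(k^{-1}\log(|\xi|/M))$ with $k$ large. Here $\beta$ is smooth and nonincreasing, equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and is concave where it exceeds $1/2$.

The function $F=\xi^2/2-G$ is convex, belongs to $\FF$, and satisfies $F(L(0))=0$. Propositions \ref{prop:bal} and \ref{prop:sign}, with $\varphi_n\equiv1$, give for $s\le NT$
\[
\frac1N\sum\Big(\frac{b_n^2}2+a_n^2-G(L)_{nn}\Big)=\frac1N\sum F(L)_{nn}\le C_{F,T}R^{-1/2}.
\]
We integrate in time and apply Lemma \ref{lem:loc} to $G$. Since $(b-p)^N\to0$ in $L^2(Q_T)$,
\[
\limsup_{N\to\infty}\iint_{Q_T}\Big(\frac{(p^N)^2}2+(a^N)^2\Big)\le\iint_{Q_T}\eta_G(U)=\iint_{Q_T}\Big(\frac{p^2}2+a^2\Big).
\]
As $U^N\rightharpoonup U$ in $L^2(Q_T)$, the convergence is strong. The functions $y^N$ are uniformly bounded on $Q_T$, so they converge in $L^2(Q_T)$ as well.

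\section{Long time behaviour and optimality}\label{sec:long}

Let $\bar p=\int_\TT p^\ini$. Consider the following properties of a function $U=(a,p)$ on $Q_T$, with $a=e^{-r/2}$:
\begin{enumerate}
\item[(a)] \eqref{region} holds, and $\partial_t\eta_F(U)+\partial_xq_F(U)\le0$ in $\mathcal D'(Q_T)$ for all smooth convex $F$;
\item[(b)] $\int_\TT p\,dx=\bar p$ and $\int_\TT r\,dx\le0$ for a.e. $t$;
\item[(c)] $\iint_{Q_T}\big[(p-\bar p)^2+ra^2\big]\ge-C$, with the constant of \eqref{virial}.
\end{enumerate}
Every limit in $L^2(Q_T)$ of a subsequence of $U^N$ satisfies (b) and (c), whatever the damping. Indeed, $a>0$ a.e. by \eqref{energy} and Fatou's lemma. Property (b) follows from the conservation of momentum and from $\sum r_n=0$, as in \eqref{strain}. Property (c) follows from \eqref{virial} and Fatou's lemma, since $re^{-r}\le1$.

The next lemma combines (c) with the scaling argument of Chen and Frid \cite{CF}.

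\begin{lemma}\label{lem:decay}
Suppose that, for each positive integer $k$, the function $U_k$ satisfies {\rm(a)--(c)} on $Q_k$. Then
\[
\frac1k\int_0^k\EE(U_k(t))\,dt\to0 .
\]
\end{lemma}

\begin{proof}
Put $V_k(t,x)=U_k(kt,kx)$ on $Q_1$. These functions are uniformly bounded. Their strains are bounded from below, and hence bounded in $L^1$ by (b).

For convex $F$, the distributions $\partial_t\eta_F(V_k)+\partial_xq_F(V_k)$ are nonpositive and are divergences of uniformly bounded fields. So they are locally bounded as measures. Every $F\in C_c^\infty(\rr)$ is a difference of smooth convex functions, and therefore Proposition \ref{prop:comp} applies to any subsequence.

Let $(a,p)$ be an a.e. limit, with $a=e^{-r/2}>0$. It does not depend on $x$, because $V_k$ has period $1/k$. By (b) and Fatou's lemma, $p=\bar p$ and $r\le0$. By (c) and dominated convergence, $\int_0^1re^{-r}\,dt\ge0$. Hence $r=0$. Thus $V_k\to(1,\bar p)$ in $L^2(Q_1)$, and the claim follows.
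\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:ent}]
The function $t\mapsto\EE(U^N(t))$ is nonincreasing, and it is nonnegative by Jensen's inequality. Suppose that \eqref{relax} fails. Then there is an $\eps>0$ such that, for each $k$, we have $\EE(U^N(k))\ge\eps$ along some subsequence. By Section \ref{sec:van}, a further subsequence converges in $L^2(Q_k)$. Its limit $U_k$ satisfies (a)--(c), and $\EE(U_k(t))\ge\eps$ for a.e. $t<k$. This contradicts Lemma \ref{lem:decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Sufficiency is contained in Theorem \ref{th:comp}. For the converse, we pass to a subsequence along which $N\gamma_N\le\Gamma$. Suppose that, for every positive integer $k$, a further subsequence converges in measure on $Q_k$ to some $U_k$. We show that $U^\ini$ is then constant.

We use the unmodified matrix $L=L(a,p)$. It satisfies $\dot L=[B,L]+E$ with $E=\gamma\diag(\Delta p_n)$, and \eqref{local} holds. The commutator term generates an orthogonal conjugation, and $\|E\|_{\rm op}\le4\gamma\|L\|_{\rm op}$. By Gronwall's lemma,
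\[
\|L(s)\|_{\rm op}\le Ce^{4\Gamma k}\qquad\text{for }s\le Nk.
\]
So $U^N$ is uniformly bounded on $Q_k$, and the subsequence converges in $L^2(Q_k)$. Consequently $(\nabla a)^N$ and $(\nabla p)^N$ tend to zero in $L^2(Q_k)$, and Lemma \ref{lem:loc} applies with $b=p$.

For $F\in C_c^\infty(\rr)$ we have $\|DF(L)E\|\le\|F'\|_\infty\|E\|$. In the macroscopic variables, the source term in \eqref{local} therefore has $L^2(Q_k)$ norm at most
\[
2\|F'\|_\infty\,N\gamma\,\|(\nabla p)^N\|_{L^2(Q_k)}\longrightarrow0 .
\]
It follows that $\partial_t\eta_F(U_k)+\partial_xq_F(U_k)=0$ on $Q_k$, with initial value $\eta_F(U^\ini)$. Since $U_k$ is bounded, this extends to all smooth $F$.

In particular, $\int_\TT\eta_F(U_k(t))\,dx=\int_\TT\eta_F(U^\ini)\,dx$ for a.e. $t<k$. This gives \eqref{region}, as in Step II of Section \ref{sec:van}, and it gives $\EE(U_k(t))=\EE(U^\ini)$. So $U_k$ satisfies (a)--(c), and Lemma \ref{lem:decay} yields $\EE(U^\ini)=0$. Since $\int_\TT r^\ini\,dx=0$, the equality case of Jensen's inequality shows that $U^\ini$ is constant, contrary to the hypothesis.
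\end{proof}

\end{document}
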